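\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\O{{\mathcal O}}
\def\V{{\mathcal V}}
\def\Ent{{\rm Ent}}
\def\ord{{\rm ord}}
\def\Aut{{\rm Aut}}
\def\eps{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\numberwithin{equation}{section}

\title[]{Gibbs stability without K\"ahler--Einstein metrics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove a conjecture of Berman by constructing a Gibbs stable Fano manifold that has no K\"ahler--Einstein metric.
\end{abstract}

\maketitle

\section{Introduction.}

Berman \cite{Be1} has proposed to construct K\"ahler--Einstein metrics on a Fano manifold $X$ by sampling random points. Put $L=-K_X$, let $s_1,\dots,s_N$ be a basis of $R_k=H^0(X,kL)$, and form the determinant
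$$
\det S(p_1,\dots,p_N)=\det(s_i(p_j)).
$$
Then $|\det S|^{-2/k}$ is a measure on $X^N$, canonical up to a constant factor. One can sample from it only if its mass is finite, and this leads to a notion of stability.

\begin{df} Let $\gamma_k(X)$ be the supremum of all $\gamma$ such that $|\det S|^{-2\gamma/k}$ is locally integrable on $X^N$. Then $X$ is {\it Gibbs stable} if $\gamma_k(X)>1$ for all large $k$, and {\it uniformly Gibbs stable} if $\liminf\gamma_k(X)>1$.
\end{df}

Berman's probabilistic analogue of the Yau--Tian--Donaldson conjecture says that $X$ is Gibbs stable if and only if it has a unique K\"ahler--Einstein metric, and that the random points then converge to the volume form of that metric. See \cite[Section 6]{Be1} and the introduction of \cite{Be2}. Fujita \cite{F} and Fujita--Odaka \cite{FO} proved that {\it uniform} Gibbs stability implies K-stability, and hence the existence of the metric. An analytic proof is in \cite{Be3}, and the uniform problem is discussed further in \cite{XZ}. The conjecture itself holds for log Fano curves \cite{Be2}. Andreasson, Berman and Svensson \cite[Conjecture 1.1]{ABS} extended it to manifolds with vector fields, while cautioning that the uniform and non uniform notions might differ.

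We will show that the conjecture is false.

\begin{thm} There is a Fano manifold $X$ of dimension $11$, with finite automorphism group, which is Gibbs stable and has no K\"ahler--Einstein metric. It is K-semistable but not K-stable, and
$$
\gamma_k(X)=1+\frac{3}{103\,k^2}+O(k^{-3}).
$$
\end{thm}

In fact $\gamma_k(X)=3/S_k$ for large $k$, where $S_k$ is the rational function (\ref{Sk}). The theorem also disproves the first equivalence in \cite[Conjecture 1.1]{ABS}. It does not contradict the uniform version of either conjecture, and the proof does not tell how large $k$ has to be.

The method has points of contact with Berndtsson's paper \cite{B}. There a question of integrability is embedded in a scale of Hermitian norms on a fixed finite dimensional space, that is, an $S^1$-invariant metric on a bundle over the disk. The answer is then read off from the exponential growth rates of the eigenvalues. Similar scales of norms appear here in two places.

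First, our $X$ is the general fiber of a $\C^*$-equivariant family whose central fiber $X_0$ is K\"ahler--Einstein. The spaces $R_k$ of the fibers form a bundle over the disk, and $kNS_k$ is the sum of its growth rates. Along the orbits of the action, the mass of Berman's measure behaves like
$$
\int_0^\infty e^{-2N(3-S_k)t}\,dt.
$$
K-stability sees only that $\lim S_k=3$, but the integral sees that $S_k<3$.

Second, we must prove integrability in all the other directions of $X^N$, and this is most of the work. Here the scales of norms are built, as in \cite[Section 3]{B}, from the truncations $\max(\psi,-t)$ of a plurisubharmonic function and from its sublevel sets.

To state the outcome, let $M$ be a projective manifold and let $L$ be an ample and globally generated line bundle on $M$, with a metric of curvature $\omega>0$. Let $\mu$ be the normalized volume form of $\omega$, and write $\Ent$ for the entropy relative to $\mu$ or its powers. We equip $R_k=H^0(M,kL)$ with the norm $\|\cdot\|$ of $L^2(\mu)$, define $\det S$ by an orthonormal basis, and put
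$$
H=-(1/k)\log|\det S|^2.
$$
For a positive definite Hermitian form $Q$ on $R_k$, let
$$
B_Q(z)=\sup_s |s(z)|^2/Q(s),\qquad \phi_Q=\frac1k\log B_Q,\qquad \lambda(Q)=\frac1{kN}\log\det Q,
$$
the determinant being taken with respect to $\|\cdot\|^2$. The energy at level $k$ of a probability measure $\nu$ on $M$ is
$$
E_k(\nu)=\sup_Q\Big(-\lambda(Q)-\int\phi_Q\,d\nu\Big).
$$

\begin{thm} Let $U_1,U_2$ be open in $M$ and let $0<\kappa<1$. Assume that for all large $k$ the following holds. Whenever $K_i\subset U_i$ are compact, $E_k(\nu)-\kappa\,\Ent(\nu)$ is bounded from above on the probability measures $\nu$ with bounded density and $\nu(K_1),\nu(K_2)\geq1/2$.

Then there is a $\gamma>1$ such that, for all large $k$, $e^{\gamma H}$ is integrable near every configuration that has at least half of its points in $U_1$ and at least half of its points in $U_2$.
\end{thm}

We prove this in the next section. We then apply it to two examples, first $X_0$ and then $X$, and combine the two to get Theorem 1.1.

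\section{The proof of Theorem 1.2.}

From now on $k$ is large. The letters $c$ and $C$ denote positive constants independent of $k$, whereas $C_k$ may depend on $k$. All of them may depend on the integer $q\geq1$ below, but not on the parameters $t$ and $T$, nor on the measures considered.

Let $\mathcal P$ be the set of $\omega$-plurisubharmonic functions with supremum $0$, with the convention that $(1/k)\log|s|^2$ is $\omega$-plurisubharmonic for $s\in R_k$. We will often use the uniform Skoda estimate
\be\label{sk}
\int e^{-\alpha\psi}d\mu\leq C_0,\qquad\psi\in\mathcal P,
\ee
valid for some $\alpha>0$, and the entropy inequality
\be\label{en}
\int f\,d\nu\leq\Ent(\nu)+\log\int e^f d\mu.
\ee

Say that $Q$ is {\it normalized} if its smallest eigenvalue is $1$. It suffices to use such forms in the definition of $E_k$. They have $\sup\phi_Q\geq0$, so
\be\label{crude}
-\int\phi_Q\,d\nu\leq\Ent(\nu)/\alpha+C.
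\ee
Since $\lambda$ is proper on the normalized forms, the supremum $E_k(\nu)$ is attained when $\Ent(\nu)<\infty$. Since $E_k(\nu)\geq-C_k$, a normalized maximizer satisfies
\be\label{max}
\lambda(Q)\leq\Ent(\nu)/\alpha+C_k.
\ee

Finally, define the {\it depth} $D_q(\psi)$ of a function $\psi$ as the least integer $t\geq1$ such that $\mu(\psi<-l)\leq e^{-2ql}$ for all integers $l\geq t$. If the depth is finite, summing a geometric series gives
\be\label{dep}
\int e^{q(-\psi-D_q(\psi))_+}d\mu\leq2.
\ee

\subsection{Scales of norms.}

For a Borel set $A\subset M$ and $t\geq0$ we put
$$
Q_{A,t}(s)=\|s\|^2+e^{kt}\int_A|s|^2d\mu.
$$

\begin{lma} If $\mu(A)\geq e^{-qt}$, then $\lambda(Q_{A,t})\geq ct-C_k$.
\end{lma}
\begin{proof} Let $l$ be the integer part of $k\min(1/2,\alpha/(2q))$. By global generation, one of finitely many fixed sections $\sigma\in R_{k-l}$ satisfies $|\sigma|\geq1/C_k$ on a set $A'\subset A$ with $\mu(A')\geq e^{-qt}/C_k$.

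Take $f\in R_l$ with $\sup|f|=1$. By (\ref{sk}) and (\ref{en}), the mean of $\log|f|^2$ over $A'$ is at least $-lqt/\alpha-C_k\geq-kt/2-C_k$. For $k\geq4q$, Jensen's inequality now gives
$$
Q_{A,t}(\sigma f)\geq e^{kt-qt-kt/2}/C_k\geq e^{kt/4}\|\sigma f\|^2/C_k.
$$
By the min-max principle, at least $\dim R_l\geq cN$ eigenvalues are at least $e^{kt/4}/C_k$. The others are at least $1$.
\end{proof}

\begin{cor} If $Q$ is normalized, then $-\int\phi_Q\,d\nu\leq C\lambda(Q)+\Ent(\nu)/2+C_k$.
\end{cor}
\begin{proof} For $A=\{\phi_Q<-t\}$ we have $Q_{A,t}\leq2Q$. By the lemma, $\mu(A)>e^{-4t}$ therefore forces $t\leq C\lambda(Q)+C_k$. This bounds $D_2(\phi_Q)$, and we conclude by (\ref{dep}) and (\ref{en}).
\end{proof}

The second scale lives on a space that does not depend on $k$. The next lemma is Demailly's approximation \cite{De}, applied to $\psi_t=\max(\psi,-t)$.

\begin{lma} Given $q$, there is a finite dimensional space $\V$ of smooth real functions with the following property. For $\psi\in\mathcal P$ and $t\geq0$ there is a function $b=b_{\psi,t}\in\V$, continuous in $\psi\in L^1$, such that
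$$
e^{q\psi_t}\leq b\leq C,\qquad\int be^{-q\psi_t}d\mu\leq C.
$$
\end{lma}
\begin{proof} Fix a sufficiently positive Hermitian line bundle $G$, and let $\V$ be the span of the functions $|\sigma|^2$ with $\sigma\in H^0(M,qL+G)$. Let $B\in\V$ be the Bergman function of the norm $\int|\sigma|^2e^{-q\psi_t}d\mu$. The Ohsawa--Takegoshi theorem gives $C_1B\geq e^{q\psi_t}$ with a uniform constant $C_1$. Moreover $B\leq C$ since $\psi_t\leq0$, and $\int Be^{-q\psi_t}d\mu=h^0(qL+G)$. Take $b=C_1B$.
\end{proof}

For almost every $w\in M^{N-1}$, the section $\det S(w,\cdot)$ is not zero. Let $s_w$ be a multiple of it with $\sup|s_w|=1$, and put $\psi^w=(1/k)\log|s_w|^2$. The following estimate is the key step. It says that the section through $N-1$ random points is very unlikely to be deep.

\begin{prop} $\displaystyle\int e^{cND_q(\psi^w)}d\mu^{N-1}(w)\leq C_k$.
\end{prop}
\begin{proof} We first claim that for a fixed set $A$ with $\mu(A)\geq e^{-9qt}$,
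\be\label{fixed}
\mu^{N-1}\{w;\ \psi^w\leq-t\text{ on }A\}\leq C_ke^{-cNt}.
\ee
Add the points one at a time, by putting
$$
Q_i(s)=Q_{A,t}(s)+e^{kt}\sum_{l\leq i}|s(w_l)|^2,\qquad\phi_i=\phi_{Q_i}-\sup\phi_{Q_i}\in\mathcal P.
$$
If $\psi^w\leq-t$ on $A$, then $Q_i(s_w)\leq2$, so $\sup B_{Q_i}\geq1/2$ for all $i$. Hence
$$
\det Q_i/\det Q_{i-1}=1+e^{kt}B_{Q_{i-1}}(w_i)\geq e^{k(t+\phi_{i-1}(w_i))}/2.
$$
On the other hand $\lambda(Q_{N-1})\leq t+C_k$, and $\lambda(Q_0)\geq ct-C_k$ by Lemma 2.1. Multiplying over $i$, we find
$$
-\sum_{i=1}^{N-1}\phi_{i-1}(w_i)\geq(cN-1)t-C_k.
$$
Since $\phi_{i-1}$ depends only on $w_1,\dots,w_{i-1}$, repeated use of (\ref{sk}) shows that the integral of $\exp(-\alpha\sum\phi_{i-1}(w_i))$ is at most $C_0^{N-1}$. Markov's inequality gives (\ref{fixed}).

Now let $t$ be large and suppose that $\mu(\psi^w<-t)>e^{-2qt}$. Take $b$ from Lemma 2.3, with $8q$ in place of $q$. Its integral over $\{\psi^w<-t\}$ is at most $Ce^{-8qt}$, so $b\leq e^{-4qt}$ on a set of measure at least $e^{-3qt}$.

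The ball of radius $C$ in $\V$, for the supremum norm, has an $e^{-4qt}$-net with at most $e^{Ct}$ elements. Let $b'$ be an element of the net closest to $b$, and put $A=\{b'\leq2e^{-4qt}\}$. Then $\mu(A)\geq e^{-3qt}$. On $A$ we have $e^{8q\psi^w}\leq3e^{-4qt}$, so $\psi^w\leq-t/3$ there. We apply (\ref{fixed}) with $t/3$ in place of $t$ and sum over the net. This gives
$$
\mu^{N-1}\{w;\ \mu(\psi^w<-t)>e^{-2qt}\}\leq C_ke^{Ct-cNt}.
$$
For large $k$ the term $Ct$ is absorbed, and the proposition follows by summing over the integers $t$.
\end{proof}

\subsection{Comparison with independent points.}

We next replace dependent points by independent ones, one at a time. This is Lindeberg's method, used for exchangeable variables in \cite{Ch}. That a gradient of low complexity leads to mean field behaviour is the theme of \cite{CD}.

Write $\delta_z$ for the empirical probability measure of a tuple $z$. With $\V$ and $C$ from Lemma 2.3, let $\mathcal G_t$ be the set of functions $(1/q)\log b$, where $b\in\V$ and $e^{-qt}\leq b\leq C$. For large $t$ these functions are bounded in absolute value by $t$, and their Lipschitz constants are $O(e^{qt})$. Put
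$$
d_t(\nu,\nu')=\frac1t\sup_{g\in\mathcal G_t}\Big|\int g\,d(\nu-\nu')\Big|.
$$
The sets $\{b>r\}$, with $b\in\V$ and $r$ real, form a Vapnik--Chervonenkis class. The law of large numbers holds uniformly over such a class, at a rate independent of the measure \cite{VC}. Integrating over the levels of $g$, we get for each $\eta>0$ an integer $j\geq2$ such that
\be\label{vc}
\int_{M^j}d_t(\delta_z,\nu)\,d\nu^j(z)\leq\eta
\ee
for all probability measures $\nu$ and all large $t$.

If $P$ is a probability measure on $M^l$ with density $\rho$, let $\Lambda(P)$ be the norm of $\log_+\rho$ in $L^2(P)$. Then $\Ent(P)\leq\Lambda(P)$, and $\Lambda$ is subadditive under products. If $f\geq0$ and $\int e^fd\mu^l\leq e^m$, then $P(f-\log\rho>m+r)\leq e^{-r}$, so
\be\label{two}
\|f\|_{L^2(P)}\leq\Lambda(P)+m+2.
\ee
Taking for $f$ the $\log_+$ of the density of a marginal, we see that passing to a marginal increases $\Lambda$ by at most $3$.

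\begin{lma} Given $\eps>0$, we can choose $q$, $R\geq1$, $\eta$ and $j$ satisfying (\ref{vc}) so that the following holds for $k$ large, $T\geq C_k$ and $t=RT$. Let $P$ be a symmetric probability measure on $M^N$ and $\nu$ a probability measure on $M$, both with bounded density. If
$$
\Lambda(P),\ \Lambda(\nu^N)\leq5NT,\qquad\int d_t(\delta_{(p_1,\dots,p_j)},\nu)\,dP(p)\leq6\eta,
$$
then $|\int H\,dP-\int H\,d\nu^N|\leq\eps NT$.
\end{lma}
\begin{proof} Let $p$ and $p'$ be independent, with laws $P$ and $\nu^N$. Put
$$
w^i=(p_1,\dots,p_{i-1},p'_{i+1},\dots,p'_N),\qquad\psi^i=\psi^{w^i}.
$$
By telescoping,
$$
\int H\,dP-\int H\,d\nu^N=\sum_i\E\big(\psi^i(p_i')-\psi^i(p_i)\big).
$$
Let $g_i=(1/q)\log b_{\psi^i,t}\in\mathcal G_t$ and $D_i=D_q(\psi^i)$. Then
$$
0\leq g_i-\psi^i\leq(D_i-t)_++r_i,\qquad r_i:=(g_i-\psi^i_t)+(-\psi^i-D_i)_+.
$$
We estimate the contributions of $r_i$, $(D_i-t)_+$ and $g_i$ in turn.

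By Lemma 2.3, (\ref{dep}) and the Cauchy--Schwarz inequality, $\int e^{qr_i/2}d\mu\leq C$. Apply (\ref{en}) to the conditional laws of $p_i$ and $p'_i$ given $w^i$. By the chain rule their expected entropies add up to $\Ent(P)$ and $\Ent(\nu^N)$ respectively. Hence, for $T$ large,
$$
\sum_i\E\big(r_i(p_i)+r_i(p'_i)\big)\leq(2/q)(10NT+CN)\leq30NT/q.
$$

The law of $w^i$ is a product of two marginals, so it has $\Lambda\leq10NT+6$. Proposition 2.4 and (\ref{two}) give $\E D_i^2\leq CT^2$ for $T\geq C_k$. Thus $\E(D_i-t)_+\leq\E D_i^2/t\leq CT/R$.

Finally let $i\leq N-j+1$. Given $w^i$, the points $p_i,\dots,p_{i+j-1}$ all have the same law, and $p'_i$ has law $\nu$. Therefore
$$
\big|\E\big(g_i(p'_i)-g_i(p_i)\big)\big|=\Big|\E\int g_i\,d(\nu-\delta_{(p_i,\dots,p_{i+j-1})})\Big|\leq6\eta t.
$$
For the remaining indices we use the bound $2t$. Altogether the difference is at most
$$
NT\,(30/q+C/R+6\eta R+2jR/N),
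$$
where $C$ depends only on $q$. We choose $q$, $R$, $\eta$, $j$ and $k$ in this order.
\end{proof}

\begin{prop} Let $0<\eps<1/2$, let $k$ be large and let $T\geq C_k$. If $\Omega\subset M^N$ is a symmetric Borel set with $\mu^N(\Omega)\geq e^{-NT}$, then some average $\nu$ of the measures $\delta_p$, $p\in\Omega$, has bounded density and satisfies
$$
\Ent(\nu)\leq(1+\eps)T,\qquad\inf_\Omega H\leq N(E_k(\nu)+3\eps T).
$$
\end{prop}
\begin{proof} Take the constants from Lemma 2.5. By (\ref{vc}), each $\delta_p$ is within $d_t$-distance $\eta$ of some $\delta_z$ with $z\in M^j$. At the cost of another $\eta$ we may take the points of $z$ in a fixed $e^{-2qt}$-net of $M$. This leaves at most $e^{CjRT}\leq e^{\eps NT}$ choices of $z$. For one of them, the symmetric set
$$
\Omega'=\{p\in\Omega;\ d_t(\delta_p,\delta_z)\leq2\eta\}
$$
has measure at least $e^{-(1+\eps)NT}$. Let $P$ be the normalized restriction of $\mu^N$ to $\Omega'$, and let $\nu=\int\delta_p\,dP$ be its one point marginal. Then
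$$
N\,\Ent(\nu)\leq\Ent(P)=\Lambda(P)\leq(1+\eps)NT.
$$

We check that Lemma 2.5 applies to $P$ and $\nu$. The function $h=\log_+(d\nu/d\mu)$ satisfies $h\leq2NT$ and $\int h\,d\nu\leq\Ent(\nu)+1\leq2T$. Hence
\be\label{h}
\Lambda(\nu^N)^2\leq N\int h^2d\nu+N^2\Big(\int h\,d\nu\Big)^2\leq8N^2T^2.
\ee
By convexity, $d_t(\delta_p,\nu)\leq4\eta$ on $\Omega'$. Moreover, $j$ independent uniform indices in $\{1,\dots,N\}$ are distinct with probability at least $1/2$. So (\ref{vc}) for the measures $\delta_p$, together with the symmetry of $P$, gives $\int d_t(\delta_{(p_1,\dots,p_j)},\delta_p)\,dP\leq2\eta$. The hypotheses of the lemma follow.

We now construct a second measure to which the lemma applies. Let $Q$ attain $E_k(\nu)$ and let $\sigma_i$ be a $Q$-orthonormal basis. The Euler--Lagrange equation says that the sections $(N/B_Q)^{1/2}\sigma_i$ are orthonormal in $L^2(\nu)$. (So $Q$ is the balanced form of \cite{BLY} and \cite{Do}.) Let $P'$ be the associated determinantal probability measure. Its density with respect to $\nu^N$ is
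$$
\rho=\frac{N^N}{N!}\,\frac{|\det S|^2}{\det Q\,\prod B_Q(p_i)}.
$$
The $l$ point marginal of $P'$ has as density $(N-l)!/N!$ times a Gram determinant with diagonal entries $N$. Hence the one point marginal is $\nu$. By Hadamard's inequality, $\rho\leq e^N$, and the $l$ point marginal is at most $2\nu^l$ for $l\leq j$. As in (\ref{h}) we get $\Lambda(P')\leq N+\sqrt{12}NT\leq5NT$, and (\ref{vc}) gives the last hypothesis of the lemma.

Applying the lemma twice, we obtain $\inf_\Omega H\leq\int H\,dP\leq\int H\,dP'+2\eps NT$. Finally,
$$
H\leq-N\lambda(Q)-\sum\phi_Q(p_i)+(N-\log\rho)/k
$$
and $\int\log\rho\,dP'\geq0$. Therefore $\int H\,dP'\leq NE_k(\nu)+N/k$.
\end{proof}

Theorem 1.2 now follows. Choose $\eps$ with $\kappa':=\kappa(1+\eps)+4\eps<1$, and fix a large $k$. A configuration as in the theorem has a neighbourhood of the form
$$
\mathcal K=\{p;\ \delta_p(K_1)\geq1/2,\ \delta_p(K_2)\geq1/2\},
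$$
with $K_i\subset U_i$ compact. Suppose that $\mathcal K\cap\{H>\kappa'NT\}$ has measure at least $e^{-NT}$. Then Proposition 2.6 and the hypothesis give $\kappa'T\leq(\kappa'-\eps)T+O(1)$, which is false for large $T$. Hence $e^{\gamma H}$ is integrable on $\mathcal K$ for $0<\gamma<1/\kappa'$. \qed

\section{Example 1: A K\"ahler--Einstein manifold with a $\C^*$-action.}

Let $u$ and $u'$ be homogeneous coordinates on two copies of $\P^3$. Take a general quartic $f(u)$ and general quadrics $q_1(u')$, $q_2(u')$, and consider the covers of $\P^3$ given by
$$
Y_1=\{\zeta^2=f(u)\},\qquad Y_2=\{w_1^2=q_1(u'),\ w_2^2=q_2(u')\}.
$$
These are smooth del Pezzo threefolds, with $-K_{Y_i}=\O(2)$, of degrees $e_1=2$ and $e_2=4$. Their automorphism groups are finite. Write the points of $\P^7$ as $[x:y]$ with $x,y\in\C^4$, and define
\be\label{fam}
X_\tau=\{x\cdot u=0,\quad y\cdot u'+\tau w_1x_0=0\}\subset\P^7\times Y_1\times Y_2,\qquad\tau\in\C.
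\ee
The two linear equations are everywhere independent, so $X_\tau$ is a $\P^5$-bundle over $Y_1\times Y_2$. By adjunction $L=-K_{X_\tau}=\O(6,1,1)$, which is ample and globally generated.

In this section we study $X_0$. It is the bundle of lines in $W_1\oplus W_2$, where $W_i$ is the pullback of $\Omega^1_{\P^3}(1)$ to $Y_i$, and $\C^*$ acts on it by scaling $x$.

The Euler sequence shows that $H^0(X_0,kL)$ has a basis of sections $s_j$ that come from the ambient space and are homogeneous in $x$, say of degree $a_j$. Put
$$
S_k=\frac1{kN}\sum_ja_j.
$$
The threefolds $Y_i$ have the same dimension and index. As in the examples of Koiso and Sakane \cite{KS}, this makes the Futaki invariant cancel. But their Hilbert polynomials
$$
\chi_i(k)=(k+1)\big(e_ik(k+2)+6\big)/6
$$
are not proportional, so a lower order term survives. (K\"ahler--Einstein manifolds with such a term were first found in \cite{OSY}.)

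\begin{lma} With $\rho_i=1-\chi_i(k-1)/\chi_i(k)$ we have
\be\label{Sk}
S_k=3-\frac{3(k+1)(\rho_2-\rho_1)}{7(1+k\rho_1)(1+k\rho_2)-k(k+1)\rho_1\rho_2}=3-\frac9{103\,k^2}+O(k^{-3}).
\ee
\end{lma}
\begin{proof} By the Euler sequence,
$$
h^0\big(Y_i,({\rm Sym}^aW_i^*)(k)\big)=\binom{a+3}3\chi_i(k)-\binom{a+2}3\chi_i(k-1)=\frac{\chi_i(k)}3\binom{a+2}2(3+a\rho_i).
$$
Put $a=3k+m$ and $a'=3k-m$. The number of $j$ with $a_j=a$ is then proportional to
$$
\binom{a+2}2\binom{a'+2}2\Big(9(1+k\rho_1)(1+k\rho_2)+3m(\rho_1-\rho_2)-m^2\rho_1\rho_2\Big).
$$
The product of the binomial coefficients defines a beta-binomial distribution. It is even in $m$ and has variance $9k(k+1)/7$. This gives the first equality. The second follows from
$$
\rho_i=1-\frac k{k+1}\Big(1-\frac{2k+1}{k^2+2k+6/e_i}\Big),
$$
which shows that $k\rho_i=3+O(1/k)$ and $\rho_2-\rho_1=3k^{-3}+O(k^{-4})$.
\end{proof}

For a valuation $v$ we write $A(v)$ for the log discrepancy. We write $S_k(v)$ for the mean of $v(s)/k$ over a basis of $R_k$ adapted to $v$, and $S(v)=\lim S_k(v)$. K-semistability means that $A\geq S$. See \cite{BJ} and \cite{Xu} for this theory.

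\begin{prop} $X_0$ has a K\"ahler--Einstein metric, and $\Aut^0(X_0)=\C^*$.
\end{prop}
\begin{proof} The bundle $\Omega^1_{\P^3}$ is stable, and the direct image of $\O_{Y_i}$ is a sum of $\O$ and negative line bundles. Hence ${\rm End}(W_i)=\C$. Since $H^0(Y_i,W_i)=0$, there are no nonzero maps between $W_1$ and $W_2$ on $Y_1\times Y_2$. As $\Aut^0(X_0)$ acts trivially on the base, it equals $\C^*$.

Let $Y=\{x\cdot u=y\cdot u'=0\}\subset\P^7\times\P^3\times\P^3$. Then $X_0$ is a Galois cover of $Y$, crepant for the pair $(Y,\frac12D)$ with $D=\{fq_1q_2=0\}$. K-polystability is preserved by such covers \cite{Z}. By \cite{CDS} it is therefore enough to prove that $(Y,\frac12D)$ is K-polystable.

We start with the special divisor $D_0=\{\prod u_i\prod u'_i=0\}$. It is invariant under the torus of diagonal automorphisms of $Y$, under permutation of the indices of $(x,u)$ and of $(y,u')$, and under the exchange of these two pairs. Together these generate a reductive group. By Zhuang's criterion \cite{Z}, $(Y,\frac12D_0)$ is K-polystable if $A(v)>S(v)$ for all divisorial valuations invariant under this group.

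By symmetry, the center of such a $v$ meets the set $Y^\circ$ where no coordinate vanishes. The products $x_iu_i$ and $y_iu'_i$ define a smooth map $Y^\circ\to\P^2\times\P^2$. On $Y^\circ$, a torus eigensection of $\O(6k,k,k)$ is a unit times the pullback of a form of bidegree $(k,k)$. Such a form has log canonical threshold at least $1/k$. Hence $v(s)\leq kA(v)$ for eigensections, and so for all sections, since $v$ is invariant. It follows that $S(v)<A(v)$.

Next we deform $D_0$ in the linear system $|\O(4,4)|$ of $\P^3\times\P^3$. For the action of $SL_4\times SL_4$, the divisor $D_0$ is semistable and $D$ is stable. Indeed, a nontrivial one parameter subgroup of $SL_4$ defines a monomial valuation on $\P^3$ with linear center. Its value on a quartic with simple normal crossings is at most its log discrepancy, with equality only if the center is a stratum. This is the Hilbert--Mumford inequality, and the quartics $f$ and $q_1q_2$ have no linear strata.

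The manifold $Y$ is rigid, since $\Omega^1_{\P^3}(1)$ is rigid and has no cohomology. In the stack of K-semistable pairs, those isomorphic to some $(Y,\frac12D')$ with $D'\in|\O(4,4)|$ GIT semistable therefore form an open set $\mathcal U$. The stack has a good moduli space, and its closed points are the K-polystable pairs \cite{Xu}. The image of the complement of $\mathcal U$ in the moduli space is closed, and it misses the image of the closed point $(Y,\frac12D_0)$.

Now $D$ specializes to $D_0$, and K-semistability is open \cite{BLX}. So for general $f,q_1,q_2$ the pair $(Y,\frac12D)$ is K-semistable, and its K-polystable degeneration is a pair $(Y,\frac12D')$ in $\mathcal U$. Since $Y$ is rigid, $D'$ lies in the closure of the orbit of $D$ under $\Aut(\P^3\times\P^3)$. As $D$ is stable and $D'$ is semistable, $D'$ lies in the orbit itself. All automorphisms of $\P^3\times\P^3$ lift to $Y$, so $(Y,\frac12D)$ is K-polystable.
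\end{proof}

The constraint in the next proposition plays the role of the moment constraint in \cite{ABS}.

\begin{prop} The hypothesis of Theorem 1.2 holds for $M=X_0$, $U_1=\{x\neq0\}$ and $U_2=\{y\neq0\}$.
\end{prop}
\begin{proof} We use the metric on $L$ induced by the Fubini--Study metric of $\P^7$ and by positively curved metrics on the $Y_i$. Since $E_k$ is lower semicontinuous, we may enlarge the $K_i$ and regularize, and so assume that $\nu$ is a smooth volume form. Let $\mathcal E$ be the primitive of the normalized Monge--Amp\`ere operator ${\rm MA}$, with $\mathcal E(0)=0$. Let $E(\nu)$ be the supremum of $\mathcal E(\phi)-\int\phi\,d\nu$ over smooth $\omega$-plurisubharmonic $\phi$.

We first compare $E_k$ with $E$ along a flat ray of norms, as in \cite[Section 7]{BBGZ}. Let $Q$ be a normalized maximizer for $E_k(\nu)$, with eigenvalues $e^{k\lambda_j}\geq1$ and orthonormal eigenvectors $\sigma_j$. Put
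$$
\phi^t=(1/k)\log\sum e^{-tk\lambda_j}|\sigma_j|^2.
$$
Then $\mathcal E(\phi^t)$ is convex in $t$, and $\phi^1=\phi_Q$. The Bergman kernel expansion gives $Ne^{-k\phi^0}{\rm MA}(\phi^0)\leq(1+\eps_k)\mu$ with $\eps_k\to0$. So the derivative of $\mathcal E(\phi^t)$ at $0$ is at least $-(1+\eps_k)\lambda(Q)$, and $\mathcal E(\phi_Q)\geq-(1+\eps_k)\lambda(Q)-C_k$. By (\ref{max}),
\be\label{EkE}
E_k(\nu)\leq E(\nu)+(\eps_k/\alpha)\Ent(\nu)+C_k.
\ee

Up to a bounded term, $\Ent(\nu)-E(\nu)$ is the K-energy of the metric with volume form $\nu$. On a K\"ahler--Einstein Fano manifold the K-energy is coercive modulo $\Aut^0$, by Darvas--Rubinstein \cite{DR}. Thus
\be\label{coer}
\Ent(\nu)-E(\nu)\geq c\inf_{g\in\C^*}E(g_*\nu)-C.
\ee
For $g\in\C^*$, the form $g^*\omega$ has a potential
$$
\theta_r=6\log\frac{e^r|x|^2+e^{-r}|y|^2}{|x|^2+|y|^2},\qquad r\in\mathbb R.
$$
The cocycle property of $\mathcal E$ gives $E(g_*\nu)=E(\nu)+\int\theta_r\,d\nu-\mathcal E(\theta_r)$. Here $\mathcal E(\theta_r)$ is linear in $r$. By the Duistermaat--Heckman formula its slope is $\lim(2S_k-6)=0$.

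We have $\theta_r\geq-6|r|$ everywhere. We also have $\theta_r\geq6|r|-C'$ on $K_1$ if $r\geq0$, and on $K_2$ if $r\leq0$, where $C'$ depends on the $K_i$. Since $\nu(K_i)\geq1/2$, it follows that $E(g_*\nu)\geq E(\nu)-C'$. By (\ref{coer}), $(1+c)E(\nu)-\Ent(\nu)$ is bounded from above, with $c$ independent of the $K_i$. Now use (\ref{EkE}).
\end{proof}

\section{Example 2: A Gibbs stable manifold without K\"ahler--Einstein metrics.}

Let $X=X_1$ in (\ref{fam}), and let $Z=\{x=0\}\subset X$, a submanifold of codimension $3$. For $\tau\neq0$ the map
$$
\Phi_\tau:X_\tau\to X,\qquad[x:y]\mapsto[\tau x:y],
$$
is an isomorphism, so our family is a test configuration for $X$. The sections $s_j$ of the previous section form a basis on $X_\tau$ for small $\tau$, and hence by homogeneity for all $\tau$. Since $X_0\cap\{y\neq0\}$ is the normal bundle of $Z$, this basis is adapted to $\ord_Z$, with $\ord_Z(s_j)=a_j$. The graded ring of $\bigoplus R_k$ with respect to $\ord_Z$ is the anticanonical ring of $X_0$.

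\begin{lma} $X$ has finite automorphism group. It is K-semistable, but not K-polystable, and it has no K\"ahler--Einstein metric.
\end{lma}
\begin{proof} $X$ is the bundle of lines in an extension $0\to W_2\to W\to W_1\to0$. Suppose that it splits. Fix a point of $Y_1$ and a vector $x$ in the fiber of $W_1$ with $x_0\neq0$. The splitting gives a holomorphic, hence constant, map $y:Y_2\to\C^4$ with $y\cdot u'=-w_1x_0$. This is impossible, since $w_1$ is not in the span of the $u'_i$.

By the first paragraph of the proof of Proposition 3.2, it follows that ${\rm End}(W)=\C$. So $\Aut^0(X)$ is trivial, and $X\not\cong X_0$. The test configuration is therefore not a product, while its Futaki invariant vanishes because $X_0$ is K\"ahler--Einstein. Hence $X$ is not K-polystable, and by \cite{T} it has no K\"ahler--Einstein metric. It is K-semistable by openness \cite{BLX}.
\end{proof}

We next show that the failure of stability is confined to $Z$.

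\begin{lma} There is a $c>0$ such that $S(v)\leq(1-c)A(v)$ for all divisorial valuations $v$ on $X$ whose center is not contained in $Z$.
\end{lma}
\begin{proof} If not, there are such valuations $v_i$ with $A(v_i)=1$ and $S(v_i)\to1$. We take a generic limit, following Blum--Jonsson \cite{BJ}.

Let $\mathbb K$ be the ultrapower of $\C$ for a nonprincipal ultrafilter on $\mathbb N$. It is isomorphic to $\C$ over a countable field of definition of $(X,Z)$, so we may identify $(X_{\mathbb K},Z_{\mathbb K})$ with $(X,Z)$. For a nonzero $s=(s^{(i)})\in R_k\otimes\mathbb K$, put $v(s)=\lim v_i(s^{(i)})$ along the ultrafilter. This is at most $k/\alpha$. It defines a valuation with $v(\mathcal I_Z)=0$.

By definition \cite{JM}, $A(v)$ is the supremum of $\sum_lv(G_l)A(\ord_{G_l})$ over log smooth models with boundary $\sum G_l$. Each such model is an ultraproduct of models over $\C$ with the same discrepancies. Hence $A(v)\leq1$.

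Let $\tilde S_m(v)$ be the integral over $t\geq0$ of the moving self-intersection number of $\{s\in R_m;\ v(s)\geq mt\}$, divided by $(mL)^{11}$. The uniform Fujita approximation of \cite[Section 5]{BJ} says that $0\leq S-\tilde S_m\leq CA/m$. Moving self-intersection numbers are preserved in ultraproducts, so
$$
S(v)\geq\tilde S_m(v)=\lim\tilde S_m(v_i)\geq1-C/m
$$
for all $m$. Since $X$ is K-semistable, $A(v)=S(v)=1$.

Such a valuation is quasi-monomial \cite{BLX}. By \cite{LXZ} its graded ring is finitely generated, and $A-S$ is linear near $v$ in the smallest rational subspace of weights containing $v$. Being nonnegative, $A-S$ vanishes there. We may thus assume that $v$ is divisorial, with the same center. It then induces a test configuration of $X$ with K-semistable central fiber, \cite{BX}, \cite{LWX}.

By $\Theta$-reductivity \cite{ABHX}, this test configuration extends over the degeneration of $X$ to $X_0$. That is, the filtration induced by $v$ on the graded ring of $\ord_Z$ is a test configuration of $X_0$ with K-semistable central fiber. By Proposition 3.2 it is a product, given by a multiple of our $\C^*$-action. So there are constants $c_1,c_2$ such that
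$$
v(s)=c_1\ord_Z(s)+c_2k
$$
for all elements $s$ of a basis of $R_k$ adapted to both valuations.

If $c_1\geq0$, taking the minimum over the basis gives $c_2=0$. Then $v=c_1\ord_Z$, which is excluded. If $c_1<0$, the spaces
$$
\{s\in R_k;\ \ord_Z(s)\geq a,\ v(s)\geq c_1a+c_2k\}
$$
form a multiplicative grading that splits the filtration of $\ord_Z$. Then $X\cong X_0$, which is also excluded.
\end{proof}

\begin{prop} The hypothesis of Theorem 1.2 holds for $M=X$ and $U_1=U_2=X\setminus Z$.
\end{prop}
\begin{proof} Let $K\subset X\setminus Z$ be compact and let $\nu(K)\geq1/2$. In this proof $\lesssim$ means inequality up to an additive constant depending on $k$ and $K$. Write $\nu=(\nu_1+\nu_2)/2$, where $\nu_2$ is the normalized restriction of $\nu$ to $K$. Let $h,h_1,h_2$ be the entropies of these measures. Since $\nu_i\leq2\nu$, we have $(h_1+h_2)/2\leq h+\log2$.

Let $Q$ be a normalized maximizer for $E_k(\nu)$, with orthonormal eigenvectors $\sigma_j$. Put $\lambda=\lambda(Q)$ and $I_i=-\int\phi_Q\,d\nu_i$, so that $E_k(\nu)=(I_1+I_2)/2-\lambda$. As in \cite{RTZ}, the inequality between arithmetic and geometric means gives
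$$
\phi_Q+\lambda\geq\psi:=\frac1{kN}\sum\log|\sigma_j|^2.
$$
By \cite{BJ}, $S_k(v)\leq(1+o(1))S(v)$ uniformly in $v$. Fix $\eps>0$ and let $k$ be large. Then K-semistability shows that $e^{-\psi/(1+\eps)}$ is integrable on $X$. Likewise Lemma 4.2 shows, with a smaller $c$, that $e^{-\psi/(1-c)}$ is integrable near $K$.

By the theorem of Demailly and Koll\'ar \cite{DK}, a convergent integral of a negative power of the modulus of a holomorphic function stays locally bounded when the function is perturbed. The set of orthonormal bases is compact, so our two integrals are bounded independently of $Q$. Now (\ref{en}) and (\ref{crude}) give
$$
I_1-\lambda\lesssim(1+\eps)h_1,\qquad I_2-\lambda\lesssim(1-c)h_2,\qquad I_2\lesssim Ch_2.
$$
Together with Corollary 2.2, this yields three estimates:
\begin{align*}
E_k(\nu)&\lesssim(1+\eps)h-ch_2/2,\\
E_k(\nu)&\lesssim(1+\eps)h+Ch_2/2-\lambda/2,\\
E_k(\nu)&\lesssim h/2+C\lambda.
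\end{align*}
Here $c$ and $C$ do not depend on $\eps$, $k$ or $K$. Average the three with weights proportional to $2C^2/c$, $2C$ and $1$. Then $h_2$ and $\lambda$ cancel, and the coefficient of $h$ is less than $1$ if $\eps$ is small.
\end{proof}

\subsection{The proof of Theorem 1.1.}

By Lemmas 3.1 and 4.1, it remains to show that $\gamma_k(X)=3/S_k$ for large $k$. The determinant vanishes to order at least $\sum a_j=kNS_k$ along $Z^N$, which has codimension $3N$. Hence $\gamma_k(X)\leq3/S_k$.

For the converse, Theorem 1.2 applies to both examples, by Propositions 3.3 and 4.3. Let $\gamma_0>1$ be an exponent that works for both. Take $k$ so large that moreover $1<3/S_k<\gamma_0$, and let $1\leq\gamma<3/S_k$.

Identify $-K_{X_\tau}$ with $\O(6,1,1)$ by the Poincar\'e residue of the equations (\ref{fam}). Our metric then defines a smooth family of volume forms $dV_\tau$. Define $\det S$ by the basis $s_j$, and consider on $X_\tau^N$ the measures
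$$
m_\tau=|\det S|^{-2\gamma/k}\,dV_\tau^N.
$$
We must show that $m_1$ has finite mass.

For $0<\tau\leq1$, put $n_\tau=(\tau^2|x|^2+|y|^2)/(|x|^2+|y|^2)\leq1$. Under $\Phi_\tau$ the residue form is multiplied by $\tau^3$, since four coordinates and one equation are multiplied by $\tau$. Thus
$$
\Phi_\tau^*dV_1=\tau^6n_\tau^{-6}dV_\tau,\qquad\Phi_\tau^*|\det S|^2=\tau^{2kNS_k}|\det S|^2\prod_in_\tau(p_i)^{-6k}.
$$
Since $\gamma\geq1$, it follows that
\be\label{scale}
\Phi_\tau^*m_1\leq\tau^{2N(3-\gamma S_k)}\,m_\tau.
\ee

For a configuration $p$, let $r(p)\in[0,\infty]$ be the $\lceil N/2\rceil$-th smallest of the values of $|x|/|y|$ at its points. This is a continuous function, and $r\circ\Phi_\tau=\tau r$. Put
$$
\mathcal K_\tau=\{p\in X_\tau^N;\ 1/2\leq r(p)\leq1\}.
$$
A configuration in $\mathcal K_0$ has at least half of its points in $\{x\neq0\}$ and at least half in $\{y\neq0\}$. By the first example, $m_0$ is finite near the compact set $\mathcal K_0$. Cover $\mathcal K_0$ by finitely many product charts of the family and apply the Demailly--Koll\'ar theorem in each. This gives an $l_0$ such that $m_\tau(\mathcal K_\tau)\leq C'$ for $0<\tau\leq2^{-l_0}$, with $C'$ independent of $\tau$. The set $\{r=0\}$ has measure zero, so (\ref{scale}) with $\tau=2^{-l}$ yields
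$$
m_1\{r\leq2^{-l_0}\}\leq C'\sum_{l\geq l_0}2^{-2lN(3-\gamma S_k)}<\infty.
$$

The remaining set $\{r\geq2^{-l_0}\}$ is compact, and each of its configurations has at least half of its points outside $Z$. By the second example, $m_1$ is finite there too. Hence $\gamma_k(X)=3/S_k>1$ for all large $k$, and Theorem 1.1 is proved. \qed

\end{document}
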